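\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\vskip3mm\begin{center}{\bf #1}\end{center}\vskip1mm}
\newcommand{\st}[2]{\medskip\par{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\db}{\bar\partial}
\newcommand{\fin}{\hfill$\square$\medskip}
\begin{document}

\title{Soliton flows of tori and the Willmore energy $12\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{\S 1. Introduction}

This article deals with the deformations of immersed tori by the flows of the modified Novikov--Veselov (mNV) hierarchy, and with the question of how long they exist. It continues Taimanov's paper \cite{T2}, whose main theorem says that each modified Korteweg--de Vries (mKdV) flow takes tori of revolution to tori of revolution of the same conformal type. We remove the rotational symmetry and find the exact range of the Willmore energy ${\cal W}=\int H^2dA$ in which the deformations never become singular.

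The hierarchy starts with Bogdanov's equation \cite{Bogd}
\[
U_t=2\,{\rm Re}\Big(U_{zzz}+3U_zV+\tfrac32UV_z\Big),\qquad V_{\bar z}=(U^2)_z. \tag{1.1}
\]
Its unknown is the potential of the Dirac operator from the generalised Weierstrass representation, and Konopelchenko \cite{Kon} noticed that its solutions therefore move surfaces locally. Taimanov \cite{T1} showed that under (1.1) a torus stays closed and keeps its conformal type and its energy as long as a solution exists. Existence was considered there for analytic tori and small times.

Grinevich and Schmidt \cite{GS} proved that the spectral curve of a torus is M\"obius invariant. They also described the higher periodic flows by means of the Cauchy--Baker--Akhiezer kernel, and proved for finite-gap potentials that these flows preserve the curve. M\"obius invariant forms of such flows were given in \cite{BPP,Bohle}.

Less is known about solutions. On the plane, the mNV equation is locally well posed \cite{Ang}, and its defocusing version is globally well posed \cite{NPT}. Equation (1.1) itself has solutions that blow up \cite{T3}. There a smoothly moving surface passes through the centre of an inversion, so the natural ambient space for a long-time theory is the conformal sphere $S^3$. We know of no earlier existence theorem for the higher flows on general smooth tori, and of no long-time theorem for such tori even under (1.1).

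We prove the following for every flow of the hierarchy.

1) Every smooth immersed torus has a unique deformation for a short time. The deformed surfaces are tori with the same conformal type, Willmore energy and spectral curve (Theorem 1).

2) If ${\cal W}\le12\pi$, the deformation exists in $S^3$ for all time and consists of smooth immersions (Theorem 2).

3) The number $12\pi$ is sharp. If the flow is not a translation of the parameter, there are immersed tori with ${\cal W}$ arbitrarily close to $12\pi$ which acquire branch points in finite time (Theorem 3).

Several ideas are borrowed. The infinitesimal Darboux transformations of \S 2 and the description of the hierarchy in \S 3 follow \cite{GS,GT}. The perturbation theory of the spectral curve goes back to Krichever \cite{Kr}, and (4.1) is a periodic analogue of an estimate from \cite{NRT}. In \S 5 we use the method of commuting flows of Killip and Vi\c{s}an \cite{KV}. Limits of Dirac operators with $L^2$ potentials were studied by Schmidt \cite{Sch} and by Ogilvie and Schmidt \cite{OS}, who bound the orders of the arising poles by the concentrated energy. In \cite{Sch} the compactness of isospectral sets is obtained below the energy $4\pi$, which no torus attains. We reach $12\pi$ by showing that the spinor of the torus forbids simple poles.

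\sect{\S 2. Representation of tori via a Dirac operator}

Let $T=\C/\Lambda$, $z=x+iy$, $\partial=\partial_z$ and $\db=\partial_{\bar z}$. Functions are integrated against $dx\,dy$, and $\la\cdot\ra$ is the mean over $T$. We identify $\R^3$ with the imaginary quaternions and denote the scalar product by $(\cdot|\cdot)$. A quaternion is written as $a=a_1+ja_2$ with $a_1,a_2\in\C$, and $a_1$ is its complex part.

For a real function $U$ on $T$ put $D=j\partial_x+k\partial_y-2U$. The equation $D\varphi=0$ for a quaternionic function on $\C$ reads
\[
\partial\varphi_1=U\varphi_2,\qquad \db\varphi_2=-U\varphi_1. \tag{2.1}
\]
Such functions are called {\it solutions}. They can be multiplied by quaternions on the right. The form
\[
\eta(a,b)=\bar a\,(j\,dy-k\,dx)\,b
=i(\bar a_1b_2\,dz+\bar a_2b_1\,d\bar z)+ji(a_1b_1\,d\bar z-a_2b_2\,dz) \tag{2.2}
\]
satisfies
\[
\overline{\eta(a,b)}=-\eta(b,a),\qquad d\eta(a,b)=(\bar a\,Db-\overline{Da}\,b)\,dx\wedge dy. \tag{2.3}
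\]

A {\it branched torus} is a map $f:T\to\R^3$ with $df=\eta(\psi,\psi)$, where $\psi\not\equiv0$ is a solution for a smooth potential $U$ and $\psi(z+\gamma)=\pm\psi(z)$ for $\gamma\in\Lambda$. It is conformal, with metric $|\psi|^4|dz|^2$ and normal $\psi^{-1}i\psi$, and
\[
\Delta f=-4U\bar\psi i\psi,\qquad {\cal W}(f)=4\int_TU^2. \tag{2.4}
\]
It is an immersion exactly when $\psi$ has no zeros, and every smooth conformal immersion of $T$ arises in this way \cite{T1,T4}.

Every smooth solution $\varphi\not\equiv0$ satisfies
\[
\Delta\log|\varphi|^2\ge-4U^2 \tag{2.5}
\]
in the sense of distributions. Off the zeros this is the inequality $K\le H^2$ for the surface $\int\eta(\varphi,\varphi)$, and at a zero the sub-mean value property is trivial. So the zeros form a closed polar set. In particular, $f$ determines $U$ and $\pm\psi$.

A function has {\it multiplier} $\mu\in{\rm Hom}(\Lambda,\C^*)$ if $\varphi(z+\gamma)=\varphi(z)\mu(\gamma)$. For $U\in L^2(T)$, the {\it spectral curve} $\Gamma(U)$ is the set of multipliers of nonzero solutions in $L^4_{loc}$. We write $(\lambda,h)$ for the multiplier $\gamma\mapsto e^{\lambda\gamma+h\bar\gamma}$.

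If $U\in H^2$, then $D$ is a holomorphic family of Fredholm operators of index zero parametrised by $\mu$. Hence $\Gamma(U)$ is locally the zero set of one holomorphic function. No open piece of such a set lies in a real torus $|\mu|={\rm const}$. Therefore
\[
\mbox{removing finitely many such tori leaves a dense subset of $\Gamma(U)$.} \tag{$*$}
\]

Let $a,b$ have multipliers $\mu_a,\mu_b$ with $|\mu_a\mu_b|\not\equiv1$. Choose a direction $v$ in which $|\mu_a\mu_b|$ grows and put
\[
\omega(a,b)(z)=\int_{-\infty}^0\eta(a,b)_{z+sv}(v)\,ds. \tag{2.6}
\]
Then $\omega(z+\gamma)=\overline{\mu_a(\gamma)}\,\omega(z)\,\mu_b(\gamma)$, and $\eta-d\omega$ is the same integral of $\iota_vd\eta$. For solutions, $\omega(a,b)$ is thus the unique primitive of $\eta(a,b)$ with this monodromy, and $\overline{\omega(a,b)}=-\omega(b,a)$.

Now let $\alpha,\beta$ be solutions with multipliers $\mu_0$ and $\bar\mu_0^{-1}$, where $|\mu_0|\not\equiv1$. For $\varphi$ with a multiplier $\mu$ such that $|\mu|\ne|\mu_0|^{\pm1}$, put
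\[
\delta U=-(\alpha\bar\beta-\beta\bar\alpha\,|\,i),\qquad
\delta\varphi=\alpha\,\omega(\beta,\varphi)-\beta\,\omega(\alpha,\varphi). \tag{2.7}
\]

\st{Proposition 1}{The function $\delta U$ is periodic, $\delta\varphi$ has multiplier $\mu$, and $D\delta\varphi-2\,\delta U\varphi$ is obtained from $D\varphi$ by a linear operator bounded in $L^2$. If $\varphi,\varphi'$ are solutions, then
\[
\eta(\delta\varphi,\varphi')+\eta(\varphi,\delta\varphi')=
d\big(\omega(\varphi,\alpha)\omega(\beta,\varphi')-\omega(\varphi,\beta)\omega(\alpha,\varphi')\big). \tag{2.8}
\]
In particular, $\delta\psi$ induces the following variation of a branched torus, which is single-valued on $T$:
\[
\delta f=\omega(\psi,\alpha)\omega(\beta,\psi)-\omega(\psi,\beta)\omega(\alpha,\psi). \tag{2.9}
\]}

Proof. The statements on periodicity follow from the monodromy of $\omega$. If $Da=0$ and $dg=\eta(b,\varphi)$, then
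\[
D(ag)=(kwj-jwk)\varphi,\qquad w=a\bar b, \tag{2.10}
\]
and $kwj-jwk=-2(w|i)$ for imaginary $w$. Applying this to both terms of $\delta\varphi$ gives $D\delta\varphi=2\,\delta U\varphi$, up to the terms coming from $\eta-d\omega$. By (2.3) these are linear and bounded in $D\varphi$. Formula (2.8) is the Leibniz rule. \fin

The complex part of $\eta(\beta,\alpha)$ is periodic. We denote the mean of its $dz$-coefficient by $[\beta,\alpha]=\la i\bar\beta_1\alpha_2\ra$. This number and all the variations above are unchanged by $(\alpha,\beta)\mapsto(\alpha s,\beta\bar s^{-1})$ with $s\in\C^*$.

\sect{\S 3. The hierarchy of modified Novikov--Veselov equations}

Let $\Lambda^*$ be the lattice of those $\xi\in\C$ for which $e_\xi=e^{\xi z-\bar\xi\bar z}$ is periodic, and write $U=\sum\hat U(\xi)e_\xi$. Let $r_0$ be one tenth of the length of the shortest nonzero vector of $\Lambda^*$. We call $\lambda$ {\it admissible} if ${\rm dist}(\lambda,\Lambda^*)>r_0/2$.

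A solution with multiplier $(\lambda,h)$ has the form $m\,e^{\lambda z+h\bar z}$, where $m$ is periodic and
\[
(\partial+\lambda)m_1=Um_2,\qquad(\db+h)m_2=-Um_1. \tag{3.1}
\]

\st{Proposition 2}{Let $U$ range over a ball in $H^2$ and let $\lambda$ be admissible and large. There is exactly one $h=h(\lambda)$ with $|h|\le r_0$ and $(\lambda,h)\in\Gamma(U)$, and $h(-\lambda)=-h(\lambda)$. The corresponding solutions are the complex multiples of one solution $\alpha(\lambda)=m(\lambda)e^{\lambda z+h\bar z}$ with $\la m_2\ra=1$. Both $h$ and $m\in H^2$ are analytic in $(U,\lambda)$. Uniformly for $U$ in a bounded subset of $C^\infty$, they have asymptotic expansions in powers of $1/\lambda$ in every $H^s$, with $m=j+O(\lambda^{-1})$ and $h=-\la U^2\ra/\lambda+O(\lambda^{-2})$.}

Proof. The operator $(\partial+\lambda)^{-1}$ is uniformly bounded on $H^s$, and has norm $O(1/|\lambda|)$ from $H^{s+1}$ to $H^s$. So (3.1) is equivalent to $(\db+h+M)m_2=0$, where $M=U(\partial+\lambda)^{-1}U$ has norm $O(1/|\lambda|)$ from $H^2$ to $H^1$. The zero-mean part of this equation determines $m_2$ from $\la m_2\ra$ by a Neumann series. For $\la m_2\ra=1$ its mean is $h=-\la Mm_2\ra$, which is solved by contraction.

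The transpose of $\db+h+M$ is minus the same operator at $(-\lambda,-h)$. The index is zero, so $h$ is odd.

On a bounded subset of $C^\infty$, (3.1) shows inductively that $m$ is bounded in every $H^s$. Suppose that $m_2$ and $h$ have expansions to order $\lambda^{-r}$. Iterating $\lambda m_1=Um_2-\partial m_1$ gives the expansion of $m_1$ to order $\lambda^{-r-1}$. Then $h=-\la Um_1\ra$ and $\db m_2=-hm_2-Um_1$ give those of $h$ and $m_2$ to the same order. \fin

Put $m^\pm=m(\pm\lambda)$ and $E=\la m_2^+m_2^-\ra=1+O(\lambda^{-2})$. For $c\in\C$ take
\[
\alpha=\alpha(\lambda)s,\qquad \beta=\alpha(-\lambda)j,\qquad s=ic/E,
\]
so that $[\beta,\alpha]=c$. Denote the resulting variation $(\delta U,\delta\psi,\delta f)$ by $Z(\lambda,c)$. For $c\ne0$, any pair with the same multipliers and with $[\beta,\alpha]=c$ gives the same variation.

Write $\omega(\psi,\alpha(\pm\lambda))=G^\pm e^{\pm(\lambda z+h\bar z)}$. By (2.2),
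\[
(\partial\pm\lambda)G_1^\pm=i\bar\psi_1m_2^\pm,\qquad(\partial\pm\lambda)G_2^\pm=-i\psi_2m_2^\pm. \tag{3.2}
\]
With the notation $\{a,b\}=a^+sj\,\overline{b^-}+a^-sj\,\overline{b^+}$, formulae (2.7) and (2.9) become
\[
\delta U=(\{m,m\}|i)=2\,{\rm Re}(cS),\qquad\delta\psi=\{m,G\},\qquad\delta f=\{G,G\}, \tag{3.3}
\]
where $S=(m_1^+m_2^-+m_2^+m_1^-)/E$.

By (2.6), $G^\pm$ is bounded in every $H^s$ uniformly in $\lambda$. Iterating (3.2), we expand it in powers of $1/\lambda$, with coefficients that are differential expressions in $\psi$. The expressions (3.3) are even in $\lambda$ and tend to zero. Hence
\[
Z(\lambda,c)\sim-2\sum_{n\ge0}Z_n(c\lambda^{-2n-2}),\qquad
Z_n(c)=\big(2\,{\rm Re}(cS_n),\,A_n(c)\psi,\,Y_n(c)\big). \tag{3.4}
\]
Here $Z_n$ is real-linear in $c$, $A_n$ is a differential operator with periodic coefficients, and $Y_n$ is a function on $T$. The expansion holds in every $H^s$, uniformly when $U$ and the solution $\psi$ range over bounded subsets of $C^\infty$.

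These are the flows of the mNV hierarchy. Indeed, let $m_2\sim1+w_1/\lambda+w_2/\lambda^2+\dots$. By (3.1), the function $V=-\partial w_1$ satisfies $\db V=\partial(U^2)$, and $2w_2-w_1^2-V$ is constant. Substitution gives
\[
S_0=U_z,\qquad S_1=U_{zzz}+3U_zV+\tfrac32UV_z.
\]
For $U=U(x)$ and $q=4U$, equations (3.1) give
\[
(\partial_x^2+q^2+q_x\partial_x^{-1}q)S=4(\lambda-h)^2S+{\rm const}\cdot q_x.
\]
The operator on the left is the recursion operator used in \cite{T2}, so in this case we recover the mKdV flows.

We need one property of $A_n$. By (3.2) and (3.3), the second component of $\delta\psi$ is
\[
cE^{-1}\big(m_2^+(\partial-\lambda)^{-1}m_2^-+m_2^-(\partial+\lambda)^{-1}m_2^+\big)\psi_2
\]
plus terms containing a factor $\bar m_1^\pm$. On an open set where $U=0$ all the coefficients of $m_1$ vanish. On such a set, therefore,
\[
(A_n(c)\psi)_2=c\,(\partial^{2n+1}+\mbox{lower order terms})\,\psi_2. \tag{3.5}
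\]

A change of the constants of integration mixes a flow with the lower ones, so we admit all linear combinations. An {\it mNV flow of order} $2n+1$ is a sum $Z=\sum_{r\le n}Z_r(c_r)=(X,A\psi,Y)$ with $c_n\ne0$. The {\it deformation} of a branched torus is a smooth family of branched tori with
\[
U_t=X,\qquad\psi_t=A\psi,\qquad f_t=Y. \tag{3.6}
\]

Proposition 1 and (3.4) give $DA\psi=2X\psi$ and $dY=\eta(A\psi,\psi)+\eta(\psi,A\psi)$. The differential of $\psi\mapsto\eta(\psi,\psi)$ is injective where $\psi\ne0$. So for a smooth family of branched tori the last equation in (3.6) implies the other two.

Finally, for large $\kappa$ choose admissible points $\lambda_r=(r+1)\kappa+O(1)$, $0\le r\le n$. Solve the Vandermonde system $\sum_rc_r'\lambda_r^{-2l-2}=-c_l/2$, $0\le l\le n$. Then $c_r'=O(\kappa^{2n+2})$, and (3.4) yields

\st{Proposition 3}{The sums $Z^\kappa=\sum_rZ(\lambda_r,c_r')=(X^\kappa,A^\kappa\psi,Y^\kappa)$ satisfy $Z^\kappa=Z+O(\kappa^{-2})$ in every $H^s$, uniformly when $U$ and the solution $\psi$ range over bounded subsets of $C^\infty$.}

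\sect{\S 4. Potentials with a given spectral curve}

All our a priori estimates come from the following fact.

\st{Proposition 4}{Let $U_0$ be smooth, $U\in L^2(T)$ and $\Gamma(U_0)\subset\Gamma(U)$. Then $U$ is smooth and $\int U^2=\int U_0^2$. If $U_0$ ranges over a bounded subset of $C^\infty$ and $U$ over a compact subset ${\cal K}$ of $L^2$, then $U$ ranges over a bounded subset of $C^\infty$.}

Proof. We enlarge ${\cal K}$ so that it contains the potentials $U_0$, and the truncations of all its elements to frequencies $|\xi|<N$ for all $N$. It can be kept compact. All estimates below are uniform on ${\cal K}$, and $\|\cdot\|$ is the $L^2$ norm.

{\it 1) Reduction to a $2\times2$ system.} Let $\lambda=\xi+g$ with $\xi\in\Lambda^*$ and $|g|,|h|\le2r_0$. Put $q=e_\xi U$, $n_1=e_\xi m_1$ and $n_2=m_2$. Then (3.1) becomes
\[
(\partial+g)n_1=qn_2,\qquad(\db+h)n_2=-\bar qn_1.
\]
Let $R_1$ and $R_2$ be the inverses of $\partial+g$ and $\db+h$ on functions of mean zero, extended by zero on constants. They are uniformly bounded from $L^{4/3}\subset H^{-1/2}$ to $H^{1/2}\subset L^4$.

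The operators $B=R_2\bar qR_1q$ and $\tilde B=R_1qR_2\bar q$ are bilinear in two copies of $U$. Their norms on $L^4$ are at most $C$ times the product of the $L^2$ norms of the copies. If the copies are two fixed exponentials, these operators are weighted shifts of Fourier coefficients, of norm $O(|\xi|^{-1/2})$ from $L^2$ to $H^{1/2}$. By approximation, their norms on $L^4$ tend to zero as $\xi\to\infty$, uniformly when both copies lie in ${\cal K}$. We take $\xi$ so large that these norms are at most $1/2$.

By the Hausdorff--Young inequality, the $L^4$ norms of $R_1q$, $R_2\bar q$, $R_2^tq$ and $R_1^t\bar q$, where $t$ denotes the transpose, are at most $Cp_\xi(U)$. Here
\[
p_\xi(U)=\Big(\sum_{\zeta\ne0}|\hat U(\zeta-\xi)|^{4/3}|\zeta|^{-4/3}\Big)^{3/4},\qquad
\sum_\xi p_\xi(U)^4\le C\|U\|^4. \tag{4.1}
\]
The last bound is the Hardy--Littlewood--Sobolev inequality $\ell^{3/2}*|\zeta|^{-4/3}\subset\ell^3$. Since $p_\xi$ is a seminorm,
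\[
\varepsilon_N=\sup_{U\in\cal K}\Big(\sum_{|\xi|\ge N}p_\xi(U)^4\Big)^{1/4}\to0\qquad(N\to\infty).
\]

The zero-mean parts of the equations express $n_1,n_2$ through their means $x_1,x_2$:
\[
n_1=(1+\tilde B)^{-1}(x_1+x_2R_1q),\qquad n_2=(1+B)^{-1}(x_2-x_1R_2\bar q).
\]
The means of the equations are then
\[
(g-a)x_1=b\,x_2,\qquad(h-\tilde a)x_2=-\tilde b\,x_1, \tag{4.2}
\]
where
\[
\begin{array}{ll}
a=-\la q(1+B)^{-1}R_2\bar q\ra,&b=\la q(1+B)^{-1}1\ra,\\[1mm]
\tilde a=-\la\bar q(1+\tilde B)^{-1}R_1q\ra,\quad&\tilde b=\la\bar q(1+\tilde B)^{-1}1\ra.
\end{array}
\]
So $(\xi+g,h)\in\Gamma(U)$ exactly when (4.2) has a nonzero solution. Complex conjugation gives
\[
\tilde a(g,h)=\overline{a(\bar h,\bar g)},\qquad\tilde b(g,h)=\overline{b(\bar h,\bar g)}. \tag{4.3}
\]

We have $|a|\le Cp_\xi$ and $|b-\hat U(-\xi)|\le Cp_\xi^2$. Hence the four functions, which are holomorphic in $(g,h)$, tend to zero as $\xi\to\infty$. So do their derivatives on the bidisc $\Pi=\{|g|,|h|\le r_0\}$.

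{\it 2) The coefficient $b$.} Let $\Theta(N)$ be the $L^2$ norm of the part of $U$ with frequencies $|\zeta|\ge N$. We claim that for large $N$
\[
\Big(\sum_{|\xi|\ge N}\sup_\Pi|b-\hat U(-\xi)|^2\Big)^{1/2}\le C\varepsilon_N\sum_{r\ge1}r2^{-r}\,\Theta\Big(\frac N{2r+1}\Big). \tag{4.4}
\]
Indeed, $b-\hat U(-\xi)=\sum_{r\ge1}(-1)^r\la qB^r1\ra$, and
\[
\la qB^r1\ra=\big\la(R_2^tq)\,\bar q\,\tilde B^{r-1}R_1q\big\ra
\]
is multilinear in $2r+1$ copies of $U$. Split $U=U^-+U^+$ at the frequency $N/(2r+1)$. For $|\xi|\ge N$ the form vanishes when all the copies are $U^-$, because their frequencies cannot add up to $-\xi$.

Replacing the copies one at a time, we obtain $2r+1$ terms. Each contains one copy of $U^+$, and its other copies are $U$ or $U^-$. By H\"older's inequality each term is at most
\[
C2^{-r}\big(p_\xi(U)p_\xi(U^+)+p_\xi(U)^2\|U^+\|\big).
\]
Now (4.4) follows from the Cauchy--Schwarz inequality and (4.1).

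{\it 3) Smoothness.} For $U_0$, (4.4) shows that $b$ and $\tilde b$ are $O(|\xi|^{-s})$ on $\Pi$ for every $s$. By Brouwer's theorem the equations $g=a+b$, $h=\tilde a-\tilde b$, written for $U_0$, have a solution in $\Pi$. Then (4.2) holds with $x_1=x_2=1$, so $(\xi+g,h)\in\Gamma(U_0)$. By (4.3),
\[
g-\bar h=a(g,h)-a(\bar h,\bar g)+b+\overline{\tilde b}.
\]
The derivatives of $a$ are small, so $d_\xi=|g-\bar h|$ is $O(|\xi|^{-s})$ for every $s$.

This point also lies on $\Gamma(U)$. Hence $(g-a)(h-\tilde a)+b\tilde b=0$ for the coefficients of $U$. By (4.3), $h-\tilde a=\overline{g-a}+O(d_\xi)$ and $\tilde b=\bar b+O(d_\xi)$. Therefore
\[
|g-a|^2+|b|^2\le Cd_\xi(|g-a|+|b|),
\]
and so $|b|\le Cd_\xi$ at this point. Together with (4.4) this gives, for every $s$ and all large $N$,
\[
\Theta(N)\le C_sN^{-s}+C\varepsilon_N\sum_{r\ge1}r2^{-r}\,\Theta\Big(\frac N{2r+1}\Big).
\]
Choose $N_s$ so that $C\varepsilon_N\sum_r r2^{-r}(2r+1)^s\le1/2$ for $N\ge N_s$. The finite number $Q_L=\sup_{N>0}\min(N,L)^s\Theta(N)$ then satisfies
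\[
Q_L\le N_s^s\|U\|+C_s+Q_L/2.
\]
Letting $L\to\infty$, we get $\Theta(N)\le C_s'N^{-s}$, with the asserted uniformity.

{\it 4) The energy.} Take $g=r_0$, and let $h_\xi=h(\xi+r_0)$ be given by Proposition 2 for $U_0$. Then $\xi h_\xi\to-\la U_0^2\ra$. For $U$, (4.2) gives $h_\xi=\tilde a-b\tilde b/(r_0-a)$, and $\tilde a=-\la\bar qR_1q\ra+O(p_\xi^2)$. Thus
\[
\xi h_\xi=-\sum_\zeta|\hat U(\zeta)|^2\frac{\xi}{\xi+\zeta+r_0}+O\big(|\xi|(p_\xi^2+|\hat U(\xi)|^2)\big).
\]
Average over $N\le|\xi|<2N$. By (4.1) the mean of the error is $O(\varepsilon_N^2+1/N)$. The mean of $\xi/(\xi+\zeta+r_0)$ is bounded uniformly in $\zeta$ and $N$, and tends to $1$ for each $\zeta$. By dominated convergence, $\la U_0^2\ra=\la U^2\ra$. \fin

\sect{\S 5. Deformations of tori via the mNV flows}

\st{Theorem 1}{For every mNV flow and every branched torus, in particular for every smooth conformal immersion $T\to\R^3$, the deformation (3.6) exists on an interval $|t|\le\tau$ and is unique. It consists of branched tori defined on the same $T$, with the same spectral curve and Willmore energy. For initial data $(U,\psi,f)$ in a bounded subset of $C^\infty$, the number $\tau$ can be chosen uniformly, and the deformations stay in a bounded subset of $C^\infty$.}

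Proof of Theorem 1.

Fix a ball ${\cal B}\subset H^2$ which contains the initial potentials together with their neighbourhoods of radius $1$. For large admissible $\lambda$, the first component $X(\lambda,c)$ of $Z(\lambda,c)$ is an analytic vector field on ${\cal B}$, and it is bounded and Lipschitz there.

{\it 1) The approximating fields preserve the spectral curve.} Let $U(t)$ be a trajectory of a finite sum of the fields $X(\lambda_r,c_r')$. Call $\mu$ exceptional at time $t$ if $|\mu|=|\mu_r|^{\pm1}$ for some $r$, where $\mu_r=(\lambda_r,h(\lambda_r))$.

As long as $\mu$ is not exceptional, the corresponding sum of the variations (2.7) defines a linear ordinary differential equation for $\varphi$, in the space of $H^2_{loc}$ functions with multiplier $\mu$. By Proposition 1, $D\varphi$ then satisfies a homogeneous linear equation with bounded coefficients. So solutions are carried to solutions, and $\mu$ neither enters nor leaves $\Gamma(U(t))$.

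By $(*)$, at each moment $dh(\lambda)/dt=0$ for a dense set of $\lambda$, and by continuity for all large admissible $\lambda$. Hence the exceptional tori do not move. Applying $(*)$ again, we see that $\Gamma(U(t))$ is constant.

{\it 2) They commute.} Let $X(\lambda,c)$ and $X(\lambda',c')$ be defined by the pairs $(\alpha,\beta)$ and $(\alpha',\beta')$. By $(*)$ and continuity, we may assume that the multiplier of $\alpha'$ is not exceptional for the first field.

Carry $\alpha',\beta'$ along the first field as above. By (2.8), the variation of $\eta(\beta',\alpha')$ is the differential of a function with periodic complex part. So $[\beta',\alpha']$ is constant, and the pair continues to define $X(\lambda',c')$. Put $J(a,b,e,g)=(a\,\omega(b,e)\,\bar g\,|\,i)$. By (2.7), the derivative of the second field along the first is $-2$ times
\[
J(\alpha,\beta,\alpha',\beta')-J(\beta,\alpha,\alpha',\beta')-J(\alpha,\beta,\beta',\alpha')+J(\beta,\alpha,\beta',\alpha').
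\]
Since $J(a,b,e,g)=J(g,e,b,a)$, this is symmetric in the two pairs. Hence the fields commute.

{\it 3) Existence.} The ball ${\cal B}$ is precompact in $L^2$. By Proposition 4, the potentials in ${\cal B}$ which have the spectral curve of one of the initial potentials form a bounded subset of $C^\infty$. By Proposition 3, the fields $X^\kappa$ are bounded in $H^2$ on this subset, uniformly in $\kappa$. By step 1, their trajectories $U^\kappa(t)$ therefore exist and stay in this subset for $|t|\le\tau$, with $\tau$ independent of $\kappa$.

Along $U^\kappa$ solve $\psi_t=A^\kappa\psi$ and $f_t=Y^\kappa$. By Proposition 1, the equations $D\psi=0$ and $df=\eta(\psi,\psi)$ persist, and $f$ remains single-valued on $T$. By elliptic regularity, the $L^2$ norm of a solution $\psi$ controls all its other norms. So Proposition 3 gives
\[
\|A^\kappa\psi\|_{L^2}\le C\|\psi\|_{L^2}, \tag{5.1}
\]
with $C$ independent of $\kappa$. Hence $\psi^\kappa$ and $f^\kappa$ are bounded in $C^\infty$ together with their time derivatives, and $\|\psi^\kappa\|_{L^2}$ is bounded below.

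By the Arzel\`a--Ascoli theorem and Proposition 3, a subsequence converges to a solution of (3.6). The equations show that it is smooth in $t$. Passing to the limit in normalised solutions with a fixed multiplier, we get $\Gamma(U(0))\subset\Gamma(U(t))$.

{\it 4) Uniqueness.} Let $U(s)$, $0\le s\le t$, be any smooth solution of $U_s=X$. Its range is bounded in $C^\infty$. We may assume that $t$ does not exceed the number $\tau$ of step 3 for this range.

Let $\Phi^s_\kappa$ be the flow of $X^\kappa$. By step 2 its differential takes $X^{\kappa'}$ to $X^{\kappa'}$ for all large $\kappa'$. Letting $\kappa'\to\infty$, we see that it takes $X$ to $X$ at smooth potentials. So $w(s)=\Phi_\kappa^{t-s}U(s)$ satisfies
\[
w'=(X-X^\kappa)(w).
\]
By step 3, $w(s)$ lies in a bounded subset of $C^\infty$ independent of $\kappa$. Proposition 3 now gives $U(t)=\Phi_\kappa^tU(0)+O(\kappa^{-2})$, which determines $U(t)$.

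The estimate (5.1) also holds for $A$, and this gives the uniqueness of $\psi$, and then of $f$. Reversing time, we obtain $\Gamma(U(t))=\Gamma(U(0))$. The energy is constant by Proposition 4. \fin

\sect{\S 6. M\"obius transformations and limits of isospectral tori}

The first assertion of the next proposition is the theorem of \cite{GS}, where a proof by finite transformations is attributed to Pinkall.

\st{Proposition 5}{A M\"obius transformation which is finite on a branched torus takes it to a branched torus with the same spectral curve, and takes its vector field $Y$ to the vector field $Y$ of the image.}

Proof. By Proposition 2 and (3.4), it suffices to transform the solutions, preserving their multipliers, and to check that $\delta f$ transforms as a tangent vector when $[\beta,\alpha]$ is kept fixed.

The map $f\mapsto\bar afa+b$ corresponds to $\psi\mapsto\psi a$ and does not change $U$, so the claim is clear. The map $f\mapsto-f$ corresponds to $(U,\psi)\mapsto(-U,i\psi)$. It takes a solution $\varphi$ to $i\varphi$, and the pair $(i\alpha,-i\beta)$ gives $-\delta f$.

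It remains to consider $\tilde f=f^{-1}$. Then $d\tilde f=\eta(\tilde\psi,\tilde\psi)$ with $\tilde\psi=\psi f^{-1}$. By (2.10), $\tilde\psi$ is a solution for the potential
\[
\tilde U=U-u_0,\qquad\mbox{where}\quad u_o=\frac{(f-o\,|\,\bar\psi i\psi)}{|f-o|^2}\quad\mbox{for } o\in\R^3. \tag{6.1}
\]
Let $\varphi$ be a solution with $|\mu|\not\equiv1$. Put $g_\varphi=\omega(\psi,\varphi)$ and $\tilde\varphi=\varphi-\tilde\psi g_\varphi$. Then $\eta(\tilde\psi,\tilde\varphi)=-d(f^{-1}g_\varphi)$. By (2.3), $\tilde\varphi$ is a solution for $\tilde U$. It has multiplier $\mu$, and it is nonzero if $\varphi$ is. By $(*)$ and symmetry, $\Gamma(\tilde U)=\Gamma(U)$.

Further, $\eta(\tilde\beta,\tilde\alpha)=\eta(\beta,\alpha)+d(\bar g_\beta f^{-1}g_\alpha)$, so $[\tilde\beta,\tilde\alpha]=[\beta,\alpha]$. Finally, (2.9) gives $\delta\tilde f=-f^{-1}\,\delta f\,f^{-1}$. \fin

Thus each mNV flow is defined on conformal immersions $T\to S^3$, by means of any stereographic projection from a point off the surface. Theorem 1 gives each immersion a unique maximal deformation through immersions.

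To study limits we use the inequality of Brezis and Merle \cite{BM} in the following form.

\medskip
(BM) {\sl Let a family of functions $v$ be bounded in $L^1$ on a disc, and let each $\Delta v$ be a measure whose negative part has mass at most $a$. If $qa<4\pi$, then $e^v$ is bounded in $L^q$ on compact subsets.}
\medskip

\noindent
Indeed, $v$ is the logarithmic potential of that negative part plus a subharmonic function which is bounded above on compact subsets. One then applies Jensen's inequality to the potential.

\st{Proposition 6}{Let $U\in L^2$. Let $\varphi$ be a solution in a punctured disc centred at $p$, locally integrable there to a power greater than $2$. Suppose that $\log|\varphi|^2$ is integrable on the disc, and that its Laplacian is a finite signed measure with an atom $4\pi\nu$ at $p$.

Then $\nu$ is an integer, called the order of $\varphi$ at $p$. There are numbers $s_r>0$, continuous in $r$, such that every sequence $r\to0$ has a subsequence along which
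\[
s_r\varphi(p+rz)\to\bar z^{\,\nu}b,\qquad|b|=1,
\]
in $L^q_{loc}(\C\setminus0)$ for all $q<\infty$. If $\nu\ge0$, the convergence holds in $L^q_{loc}(\C)$, and near $p$ the function $\varphi$ lies in every $L^q$ and is a solution.}

Proof. Write $\log|\varphi|^2=2\nu\log|z-p|+v$. The measure $\Delta v$ has no atom at $p$. By dominated convergence in the formula for the gradient of its potential, the gradient of $v(p+rz)$ tends to zero in $L^1_{loc}(\C)$. So $v(p+rz)$, less its mean over the unit disc, tends to zero in $L^1_{loc}$. By (BM), the exponential of this difference tends to $1$ in every $L^q_{loc}$.

This defines $s_r$ so that $\varphi_r=s_r\varphi(p+rz)$ satisfies $|\varphi_r|^2|z|^{-2\nu}\to1$ in every $L^q_{loc}(\C)$. The function $\varphi_r$ is a solution for the potential $rU(p+rz)$, which tends to zero in $L^2_{loc}$. By elliptic estimates a subsequence converges on $\C\setminus0$ to some $\varphi^*$.

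The functions $\bar\varphi^*_1$ and $\varphi^*_2$ are holomorphic, and $|\varphi^*|^2=|z|^{2\nu}$. Parseval's identity on circles shows that $\nu$ is an integer and $\varphi^*=\bar z^\nu b$. If $\nu\ge0$, the $L^q$ bounds hold across the origin. A cut-off function then shows that the puncture is removable. \fin

The next proposition is the inequality of Li and Yau \cite{LY}, with the remainder from Simon's monotonicity formula \cite{Si}. We include the proof because our limits are not smooth a priori.

\st{Proposition 7}{Let $U\in L^2(T)$, and let $\psi$ be a solution with multipliers $\pm1$ which satisfies the hypotheses of Proposition 6 at every point, with $\nu\ge0$. Let $f:T\to\R^3$ satisfy $df=\eta(\psi,\psi)$. Then for every $o\in f(T)$
\[
\pi\sum_{f(p)=o}(2\nu(p)+1)+\int_T(U-u_o)^2\le\int_TU^2. \tag{6.2}
\]}

Proof. Let $o=0$. The function $\psi$ lies in every $L^q$, and in $W^{1,q}$ for $q<2$. So $f$ is continuous and (2.4) holds. Put $\theta(\rho)=\rho^{-2}\int_{|f|<\rho}|\psi|^4$. Testing (2.4) against $f/\max(|f|,\rho)^2$, we get
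\[
\theta(\rho)+\int_{|f|\ge\rho}(U-u_0)^2=\int_{|f|\ge\rho}U^2+\frac2{\rho^2}\int_{|f|<\rho}U(f|\bar\psi i\psi).
\]
The last term is at most $2(\theta\int_{|f|<\rho}U^2)^{1/2}$ in modulus. The set $\{f=0\}$ is null, since $\psi\ne0$ almost everywhere. Hence $\theta$ is bounded, and $\theta\to\int U^2-\int(U-u_0)^2$ as $\rho\to0$.

Let $f(p)=0$. By Proposition 6, the maps $s_r^2r^{-1}f(p+rz)$ subconverge in every $W^{1,q}_{loc}(\C)$ to a $(2\nu+1)$-fold covering of a plane through the origin. The scale $\rho=r/s_r^2$ is continuous in $r$ and tends to zero with $r$. So any neighbourhood of $p$ contributes at least $(2\nu+1)\pi$ to the limit of $\theta$. \fin

\st{Proposition 8}{Let $F_l:T\to S^3$ be smooth conformal immersions with one and the same spectral curve, and with energy ${\cal W}_0\le12\pi$. After M\"obius transformations and a stereographic projection, a subsequence converges in $C^\infty$, together with its potentials and spinors, to a branched torus $f$. This $f$ is an immersion, unless ${\cal W}_0=12\pi$ and $f(T)$ lies in a round sphere.}

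Proof. We pass to subsequences without comment. Let $\Gamma(U_0)$ be the common spectral curve, with $U_0$ smooth.

{\it 1) Normalisation.} By Hersch's balancing lemma (see \cite{LY}), a M\"obius transformation achieves $\int_TF_l\,dx\,dy=0$ in $\R^4\supset S^3$. The area of $F_l$ is at most ${\cal W}_0$. For a ball $B_\rho\subset\R^4$ centred on the surface, Simon's inequality \cite{Si} says that
\[
\pi\le C\Big(\rho^{-2}{\rm Area}(F_l\cap B_\rho)+\int_{B_\rho}|\vec H|^2dA\Big).
\]
There are at least $c\rho^{-3}$ disjoint balls of radius $2\rho$ centred on $S^3$. If the surface met all the concentric balls of radius $\rho$, summation would give $c\rho^{-3}\le C(\rho^{-2}+1){\cal W}_0$. This is false for a fixed small $\rho$.

After a rotation, $F_l$ therefore stays at a fixed distance from the north pole. The projections $f_l$ from this pole are uniformly bounded and have bounded area, so their spinors $\psi_l$ are bounded in $L^4$. No subsequence of $f_l$ converges in $L^1$ to a constant, because of the balancing.

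We may assume that the $\psi_l$ have the same multiplier, that $U_l\to U$ weakly in $L^2$, and that the measures $4U_l^2dx\,dy$ converge weakly to a measure $\sigma\ge4U^2dx\,dy$ of mass ${\cal W}_0$. Let $\Sigma$ be the finite set of points where $\sigma$ has an atom of mass at least $4\pi$.

{\it 2) Limits of solutions.} Let $\varphi_l\ne0$ be solutions for $U_l$ with a fixed multiplier. Then $\log|\varphi_l|^2$ is a fixed linear function plus a periodic function $v_l$. Normalise $\varphi_l$ so that $\la v_l\ra=0$.

By (2.5), $\Delta v_l+4U_l^2$ is a positive measure of mass ${\cal W}_0$. Hence $v_l\to v$ in $L^1$ and almost everywhere, and $\Delta v$ is a finite measure with $\Delta v\ge-\sigma$. By (BM), off $\Sigma$ the $\varphi_l$ are locally bounded in $L^q$ for some $q>2$. By the equation they are locally bounded in $W^{1,q}$ for some $q>1$.

So they converge in $L^2_{loc}$ off $\Sigma$ to a solution $\varphi$ for $U$. Proposition 6 applies to $\varphi$ at every point, and
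\[
4\pi\nu_\varphi(p)\ge-\sigma(\{p\}). \tag{6.3}
\]

We apply this to $\psi_l$. The means of $\log|\psi_l|^2$ are bounded above by Jensen's inequality. If they tended to $-\infty$, then $\psi_l\to0$ almost everywhere and $df_l\to0$ in $L^1$, which step 1 excludes. So no renormalisation is needed, and $\psi_l\to\psi$ in $L^q$ for $q<4$. Also $f_l\to f$ in $W^{1,1}(T)$, with $df=\eta(\psi,\psi)$.

The means of $\log|\psi|^2$ over circles of radius $r$ about $p$ are $(2\nu_\psi(p)+o(1))\log r$. Since $\psi\in L^4$, Jensen's inequality gives $\nu_\psi\ge0$ everywhere. Thus Proposition 7 applies to $f$.

{\it 3) Strong convergence when $\nu_\psi\equiv0$.} By (6.2), $4\int U^2\ge4\pi$. Suppose that equality holds. Then $f$ is injective, and $U=u_o$ almost everywhere for each $o\in f(T)$. Choose a point $z$ with $\psi(z)\ne0$ at which this holds for a countable dense set of $o$. The equation $U(z)=u_o(z)$ confines these $o$ to a sphere or a plane. A torus has no continuous injection into either, so in fact $4\int U^2>4\pi$.

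Since ${\cal W}_0\le12\pi$, all atoms of $\sigma$ are therefore smaller than $8\pi$. Take $\mu\in\Gamma(U_0)$, and let $\varphi$ be a limit of solutions $\varphi_l$ with multiplier $\mu$. By (6.3), $\nu_\varphi\ge-1$.

Suppose that $\nu_\varphi(p)=-1$. Let $\vartheta$ be a cut-off function equal to $1$ near $p$, with small support. The forms $\eta(\psi_l,\varphi_l)$ are closed on a whole disc around $p$, so
\[
\int d\vartheta\wedge\eta(\psi_l,\varphi_l)=0.
\]
This identity passes to $(\psi,\varphi)$. By Proposition 6 it then passes to their blow-ups at $p$, which are $a$ and $\bar z^{-1}b$ with $|a|=|b|=1$. But the period of $\eta(a,\bar z^{-1}b)$ around the origin is $2\pi\bar ajb\ne0$. This is a contradiction.

Hence $\nu_\varphi\ge0$ everywhere, and $\mu\in\Gamma(U)$ by Proposition 6. So $\Gamma(U_0)\subset\Gamma(U)$. Proposition 4 gives $4\int U^2={\cal W}_0$, and $U_l\to U$ strongly in $L^2$.

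{\it 4) Smooth convergence.} If instead $\nu_\psi(p)\ge1$ at some point, then (6.2) gives $4\int U^2\ge12\pi$. So ${\cal W}_0=12\pi$, and again $U_l\to U$ strongly.

In both cases Proposition 4 shows that the $U_l$ are bounded in $C^\infty$. So are $\psi_l$ and $f_l$, and the convergence is smooth. A smooth solution has positive order at each of its zeros. Thus $f$ is an immersion if $\nu_\psi\equiv0$.

{\it 5) The case of equality.} Let $\nu_\psi(p)\ge1$, and translate so that $p=0$ and $f(0)=0$. Since $\int U^2=3\pi$, (6.2) shows that $\nu_\psi(0)=1$, that $f$ has no other zero, and that $U=u_0$. Hence $|\psi|$ is comparable to $|z|$ near $0$, and $|f|$ to $|z|^3$.

By (6.1), $\tilde f=f^{-1}$ has zero potential on $T\setminus0$. So the components $\chi_1=\overline{\tilde\psi_1}$ and $\chi_2=\tilde\psi_2$ of its spinor are holomorphic there, and $|\tilde\psi|$ is comparable to $|z|^{-2}$. After a rotation and a dilation,
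\[
\chi_1=z^{-2}+O(z^{-1}),\qquad\chi_2=bz^{-1}+O(1).
\]
By (2.2),
\[
\begin{aligned}
\tilde f&=i\big(-{\rm Re}(bz^{-2})+O(|z|^{-1})\big)+ji\big(-\tfrac13\bar z^{-3}+O(|z|^{-2})\big),\\
\overline{\tilde\psi}\,i\,\tilde\psi&=i\big(|z|^{-4}+O(|z|^{-3})\big)-2ji\big(b\bar z^{-2}z^{-1}+O(|z|^{-2})\big).
\end{aligned}
\]
Applying (6.1) to $\tilde f$, we obtain $U=3\,{\rm Re}(b\bar z/z)+O(|z|)$. Since $U$ is continuous, $b=0$. So $\chi_2$ is a bounded entire function, that is, a constant.

Suppose that $\chi_2\ne0$. Then $\tilde f$ is a complete immersed minimal torus whose Gauss map $\chi_1/\chi_2$ has degree two, with a double pole at the end. By L\'opez's theorem \cite{Lo}, the only complete orientable minimal surface in $\R^3$ of genus one and total curvature $-8\pi$ is the Chen--Gackstatter surface. Its Gauss map, a multiple of $\wp'/\wp$, is unbranched at the end. This is a contradiction.

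Hence $\chi_2=0$ and $\tilde f$ lies in a plane. Since $U\not\equiv0$, the surface $f$ is not planar, so it lies in a round sphere. \fin

\sect{\S 7. Existence for all time and the formation of branch points}

\st{Theorem 2}{Let $F:T\to S^3$ be a smooth conformal immersion with ${\cal W}(F)\le12\pi$. Then its deformation by any mNV flow exists for all $t\in\R$. It consists of smooth conformal immersions of $T$ with the same spectral curve and Willmore energy. If ${\cal W}(F)<12\pi$, then modulo M\"obius transformations the trajectory lies in a $C^\infty$-compact set of immersions.}

Proof of Theorem 2.

Suppose that the maximal deformation $F(t)$ ends at a finite time $t_*>0$; negative times are treated in the same way. Let $t_l\to t_*$. By Proposition 8 we may assume that $f_l=M_l\circ F(t_l)$ converges smoothly to a branched torus $f$, where the $M_l$ are M\"obius maps onto $\R^3\cup\infty$.

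By Theorem 1, the deformations $f_l(t)$ exist on a common interval $|t|\le\tau$, and we take $\tau<t_*$. By compactness and uniqueness they converge smoothly to the deformation $f(t)$ of $f$. By Proposition 5 and uniqueness, $f_l(t)=M_l\circ F(t_l+t)$ for $-\tau\le t\le0$.

If $f$ is an immersion, then the $f_l(t)$ are immersions on a smaller interval independent of $l$. For large $l$ they continue $F(t)$ beyond $t_*$, which is a contradiction.

Otherwise $f$ lies in a round sphere and is fixed by the inversion in this sphere. Decrease $\tau$ so that $f(t)$ avoids its centre. By Proposition 5 and uniqueness, $f(t)$ is also fixed by the inversion, and so lies in the sphere.

Now consider the M\"obius invariant form $(H^2-K)\,dA$ of the surface $f_l(-\tau)=M_l\circ F(t_l-\tau)$. It tends to zero on the dense set where $f(-\tau)$ is an immersion. It also tends to the corresponding form of $F(t_*-\tau)$. So the immersed torus $F(t_*-\tau)$ is totally umbilic, which is impossible.

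The last assertion of the theorem is Proposition 8. \fin

\st{Theorem 3}{For every mNV flow of order $2n+1\ge3$ and every $\varepsilon>0$ there is a smooth immersed torus with ${\cal W}<12\pi+\varepsilon$ whose deformation converges smoothly, at a finite time, to a map with branch points. In particular, it cannot be continued through immersions into $S^3$.}

Proof of Theorem 3.

We construct the final surface and run the flow backwards.

Write the unit sphere as a graph near a point, and cut the graph function off at a small scale $\rho$. The second derivatives stay bounded, so the energy changes by $O(\rho^2)$. This gives an embedded sphere $S_0$ with ${\cal W}(S_0)<4\pi+\varepsilon/4$ which contains a flat disc. We place the disc in the plane spanned by $j$ and $k$.

Take the cyclic threefold covering of $S_0$ branched over three points of this disc. By the Riemann--Hurwitz formula it is a torus, and its energy is $3{\cal W}(S_0)$. Near each branch point, in a suitable coordinate $w$, it is the surface with spinor $\bar w$.

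Let $N_s(w)$ be the minimal surface with spinor $\bar w+jsw^{2n+1}$, where $s>0$ and $N_s(0)=N_0(0)$. Near each branch point replace $N_0$ by $N_0+\vartheta(N_s-N_0)$, where $\vartheta$ is a fixed cut-off function equal to $1$ near $w=0$. For small $s$ we obtain a smooth map $f$ which is an immersion off the three points and has energy less than $12\pi+\varepsilon$.

The induced conformal structure extends over the three points by means of $w$. Uniformise it as $T=\C/\Lambda$. Then $f$ is a branched torus whose spinor vanishes only at these points. Near each such point $p$ we have $U=0$, and the functions $\bar\psi_1$ and $\psi_2$ are holomorphic, with zeros of orders exactly $1$ and $2n+1$.

Let $\psi(z,t)$ be the spinor of the deformation given by Theorem 1. At $(p,0)$ the derivatives $\psi_x$ and $\psi_y$ span the plane $\C$ in the quaternions. By (3.5), the second component of $\psi_t$ is
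\[
c_n\,\partial^{2n+1}\psi_2(p)\ne0.
\]
So the map $(x,y,t)\mapsto\psi$ is an immersion at $(p,0)$, and this zero is isolated.

Consequently $\psi(\cdot,t)$ has no zeros for $-t_*\le t<0$ if $t_*$ is small. The immersed torus $f(-t_*)$ has energy less than $12\pi+\varepsilon$, and by uniqueness its deformation reaches $f$ at time $t_*$. \fin

Theorems 2 and 3 settle the question for immersions. The singularities in Theorem 3 are mild, since the deformation passes through them as a family of branched tori. We do not know whether this is always so.

\st{Problem}{Can the deformation of every immersed torus with ${\cal W}>12\pi$ be continued for all time in a suitable class of branched conformal maps into $S^3$?}

\end{document}
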